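\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\otp}{\operatorname{otp}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\rest}{\mathord{\upharpoonright}}

\title{The Generalized Continuum Hypothesis in $L[s]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove in $ZFC$ that $L[s]$ satisfies $GCH$ for every $\omega$-sequence $s$ of ordinals. More generally, if $V=L[s]$ for a set of ordinals $s$ of cardinality at most $\kappa^+$, then $2^\kappa=\kappa^+$, and $V$ is a generic extension, by a Prikry system, of the core model over a subset of $\kappa^+$. The bound on the cardinality of $s$ is best possible.
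\end{abstract}

\section{Introduction}

We work in $ZFC$. G\"odel's proof of $GCH$ in $L$ relativizes to $L[A]$ at cardinals which are large compared to $A$. The sharp form of this observation is due to Hajnal (see \cite{Hajnal}):

\begin{theorem}[Hajnal]
\label{hajnal}
If $V=L[A]$ and $A\subseteq\kappa^+$, then $2^\kappa=\kappa^+$.
\end{theorem}

The hypothesis restricts the location of $A$ as well as its size, and the proof depends on this: a small elementary substructure collapses $A$ to one of its own initial segments. Suppose instead that $s$ is an $\omega$-sequence of arbitrary ordinals. Then different substructures collapse $s$ to different sequences, and there is no evident bound on the number of these. Whether $L[s]$ must satisfy $GCH$, or even $CH$, is a question which we believe is due to Woodin.

In the absence of large cardinals it is answered by the covering lemma (see \cite{DJ}):

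\begin{theorem}[Jensen]
If $0^\#$ does not exist, then every set of ordinals $s$ is contained in a set $Y\in L$ with $|Y|\leq|s|+\aleph_1$.
\end{theorem}

For countable $s$, the position of $s$ inside $Y$ is coded by some $A\subseteq\omega_1$, and Theorem \ref{hajnal} applies. Two things prevent this argument from working in general. First, $s$ can code any real, so $L[s]$ may have inner models with very large cardinals, for which no covering lemma is known. Second, covering over a model $W$ other than $L$ only shows that the universe is $W[A]$ for a small set $A$. That does not suffice, even if $W$ satisfies $GCH$ (see \cite{SW}):

\begin{theorem}[Shelah, Woodin]
It is consistent relative to large cardinals that $V=W[r]$, where $r$ is a real, $W$ is an inner model of $GCH$ with the same cardinals as $V$, and $CH$ fails in $V$.
\end{theorem}

Our main theorem describes the models $L[s]$ without any assumption about large cardinals. Here $K(A)$ is the core model built over $A$. Prikry systems are defined in Section \ref{background}.

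\begin{theorem}
\label{main thm}
Let $\kappa$ be an infinite cardinal, and suppose $V=L[s]$ for a set of ordinals $s$ with $|s|\leq\kappa^+$. Then there is $A\subseteq\kappa^+$ such that
\begin{enumerate}
    \item $K(A)$ exists and has at most $\kappa^+$ measurable cardinals,
    \item $H_{\kappa^{++}}\subseteq K(A)$, and
    \item $V$ is a generic extension of $K(A)$ by a Prikry system.
\end{enumerate}
\end{theorem}

The Prikry system cannot be omitted: if $s$ is Prikry generic over $L[U]$, then $L[s]=L[U][s]$. It follows from the theorem that only the size of $A$ matters in Theorem \ref{hajnal}:

\begin{corollary}
\label{main cor}
If $V=L[s]$ for a set of ordinals $s$ with $|s|\leq\kappa^+$, then $2^\kappa=\kappa^+$.
\end{corollary}

This fails for $|s|=\kappa^{++}$, as one sees by adding $\kappa^{++}$ Cohen reals to $L$. An $\omega$-sequence $s$ is coded, through the pairing function, by a set of ordinals which is countable in $L[s]$. Applying the corollary inside $L[s]$ at every $\kappa$ answers the question above:

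\begin{corollary}
$L[s]\models GCH$ for every $\omega$-sequence $s$ of ordinals.
\end{corollary}

The proof of Theorem \ref{main thm} has two parts, one for each of the difficulties just mentioned. In the first we show that the large cardinals of $L[s]$ are confined to a small parameter: over a suitable $A\subseteq\kappa^+$, inner models have few measurable cardinals. For this we replace $s$ by a set of ordinals which are critical points of many iterations simultaneously. The step is modelled on Solovay's representation of ordinals by uniform indiscernibles. The idea of making sequences of ordinals generic over an iterated ultrapower for a Prikry-type forcing also appears in Mitchell's analysis of the Chang model \cite{Chang}, where much stronger mice are used to treat all $\omega$-sequences at once. In the second part we apply the covering lemma over $K(A)$. As in Shelah's work on $CH$ in $W[r]$ (see \cite[Chapter VII]{Shelah}), what matters is that the covering sets can be taken to be elementary substructures. This lets us compute the collapses of $s$ from bounded subsets of $\kappa^{++}$ in $K(A)$ and one fixed subset of $\kappa^+$.

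\section{Background and Notation}
\label{background}

We use the theory of core models for sequences of measures, as presented in \cite{Mitchell} and \cite{Zeman}. Throughout, $\kappa$ is an infinite cardinal and
\[
\mu=\kappa^{++}.
\]
We say a set of ordinals $A$ \emph{codes} $a$ if $a\in L[A]$. Every element of $H_\mu$ is coded by a subset of $\kappa^+$. ``Having $\theta$ measurable cardinals'' refers to their order type being at least $\theta$.

\subsubsection*{Prikry Systems}

Let $W$ be a transitive model of set theory. A \emph{discrete sequence of measures} of $W$ is a sequence $\langle U_\iota:\iota<\theta\rangle\in W$ such that, in $W$, each $U_\iota$ is a normal measure on some $d_\iota>\theta$, and the $d_\iota$ are strictly increasing. When such a sequence is understood, $\forall^\iota y$ means ``for $U_\iota$-almost all $y$.''

A \emph{Prikry system} for this sequence over $W$ is a sequence $C=\langle C_\iota:\iota<\theta\rangle$ such that
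\begin{enumerate}
    \item $C_\iota\subseteq d_\iota\setminus\sup_{\iota'<\iota}d_{\iota'}$ and $\otp(C_\iota)\leq\omega$, and
    \item $\bigcup_{\iota<\theta}(C_\iota\setminus X_\iota)$ is finite whenever $\langle X_\iota:\iota<\theta\rangle\in W$ and $X_\iota\in U_\iota$ for all $\iota$.
\end{enumerate}
We write $\tilde C=\bigcup_\iota C_\iota$. The following analogue of Mathias's criterion is due to Fuchs \cite{Fuchs}.

\begin{fact}
\label{fuchs}
Suppose $W$ is an inner model of $ZFC$, $C$ is a Prikry system over $W$, and $\langle\otp(C_\iota):\iota<\theta\rangle\in W$. Then $W[C]$ is a generic extension of $W$ by generalized Prikry forcing. If $\alpha<d_\iota$ for all $\iota$, then $W$ and $W[C]$ have the same subsets of $\alpha$.
\end{fact}

\subsubsection*{Iterated Ultrapowers}

A \emph{measure structure} is a transitive model $M$ of $ZFC^-$ of cardinality $\kappa^+$, together with a discrete sequence $\langle U_\iota:\iota\leq\theta_M\rangle$ of measures of $M$. We require that the critical point $\lambda_\iota$ of $U_\iota$ is above $\kappa^+$, that $V_{\lambda_\iota}^M\in M$, and that all linear iterates of $M$ by these measures and their images are wellfounded.

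Let $\ell$ be a sequence of ordinals with $\dom(\ell)\leq\theta_M+1$. Iterate $M$ by applying $U_0$ and its images $\ell_0$ times, then the images of $U_1$ a further $\ell_1$ times, and so on, taking direct limits at limit stages. Call the resulting embedding $j^\ell:M\to M^\ell$. The critical point used at step $\zeta<\ell_\iota$ of block $\iota$ is $e^\ell(\iota,\zeta)$. These ordinals increase with the lexicographic order on the pairs $(\iota,\zeta)$.

If $\tau=\dom(\ell)\leq\theta_M$, let $I(M,\ell)$ be the class of critical points obtained by iterating $M^\ell$ through all the ordinals by $j^\ell(U_\tau)$ and its images. It is closed and unbounded. All of these constructions are absolute to inner models containing $M$ and $\ell$. The next fact is part of the basic theory of iterated ultrapowers (see \cite{Kunen}).

\begin{fact}
\label{kunen}
Every element of $M^\ell$ has the form $j^\ell(f)(e_1,\dots,e_n)$, where $f\in M$ and $e_1<\dots<e_n$ are critical points of the iteration. For any critical points $e_1<\dots<e_n$, with $e_i$ in block $\iota_i$, and any $a\in M$,
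\[
M^\ell\models\varphi(j^\ell(a),e_1,\dots,e_n)\iff M\models\forall^{\iota_1}y_1\cdots\forall^{\iota_n}y_n\,\varphi(a,y_1,\dots,y_n).
\]
\end{fact}

Suppose $A\subseteq\kappa^+$, $\theta<\mu$, and an inner model $W$ containing $A$ has $\theta+1$ measurable cardinals above $\max(\kappa^+,\theta)$. Then there is a measure structure $M$ with $A\in M$ and $\theta_M=\theta$. Indeed, $W$ is linearly iterable by its own measures, so we may collapse an elementary substructure of a large $H_\chi^W$ which has cardinality $\kappa^+$ and includes $\kappa^+\cup\theta$.

\subsubsection*{The Core Model over a Set}

Let $\tau$ be an uncountable cardinal and $A\subseteq\tau$. An $A$-premouse is built over $(\tau,A)$, and the measures on its sequence have critical points above $\tau$. We write $W|\alpha$ for the level of $W$ of height $\alpha$, without a top measure.

Suppose no inner model containing $A$ has an inaccessible limit of measurable cardinals above $\tau$. Then the core model $K(A)$ exists. It is an iterable proper class $A$-premouse, its measures have Mitchell order zero, and its iterations are linear. The version of $K(A)$ computed in an inner model is iterable in $V$. We use the following standard properties, relativized to $A$ (see \cite[Chapter 7]{Zeman} and \cite{Mitchell}).

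\begin{fact}
\label{core model}
Under the hypothesis above:
\begin{enumerate}
    \item \label{weak covering} If $\nu>\tau$ is a singular cardinal, then $\nu$ is singular or measurable in $K(A)$, and $(\nu^+)^{K(A)}=\nu^+$.
    \item \label{universal} An iterable proper class $A$-premouse which correctly computes the successors of all sufficiently large singular cardinals is a non-dropping normal iterate of $K(A)$.
    \item \label{rigid} If there is an elementary embedding from $K(A)$ into a transitive class with critical point $\lambda>\tau$, then the sequence of $K(A)$ has a total measure on $\lambda$.
\end{enumerate}
\end{fact}

The hypothesis holds if, for some ordinal $\theta$, no inner model containing $A$ has $\theta$ measurable cardinals above $\tau$. This is because an inaccessible limit of measurable cardinals can be moved above $\theta$ by iterating a measure.

\begin{fact}
\label{covering}
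Suppose $A\subseteq\kappa^+$, $\theta<\mu$, and no inner model containing $A$ has $\theta$ measurable cardinals above $\kappa^+$. Then there is a Prikry system $C$ over $K(A)$, for the total measures of $K(A)$ with critical point above $\mu$, which has the following property. For every $\lambda\geq\mu$ and every $F:[\lambda]^{<\omega}\to\lambda$, there are $\rho<\mu$ and a function $h\in K(A)$ such that the set
\[
Y=\{h(\xi,w):\xi<\rho\ \wedge\ w\in[\tilde C]^{<\omega}\}
\]
satisfies $\kappa^+\subseteq Y\subseteq\lambda$ and is closed under $F$.
\end{fact}

This is the covering lemma for short sequences of measures (see \cite{Koepke} and \cite[Section 4]{Mitchell}), relativized to $A$ and stated in its strong form. It is often quoted with the weaker conclusion that each set of ordinals of size $\kappa^+$ is contained in such a $Y$. We need the closure under $F$, which is what the proof of the covering lemma provides. There $Y=X\cap\lambda$ and $\rho=X\cap\mu$ for an elementary substructure $X$ of some $H_\chi$. The substructure is drawn from a stationary set, so it may be taken to contain $F$. The function $h$ comes from the Skolem functions of the mice lifted along the uncollapse map of $X$. The indiscernibles associated with $X$ agree with $C$ up to a finite set, and that difference is absorbed into $h$.

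In Fact \ref{covering} the sequence of order types of the $C_\iota$ need not belong to $K(A)$, so $C$ is not asserted to be generic.

\section{The Proof}

This section contains the proofs of Theorem \ref{main thm} and Corollary \ref{main cor}. Fix a set of ordinals $s$ such that $V=L[s]$ and $|s|\leq\kappa^+$.

\begin{definition}
An ordinal $c\geq\mu$ is \emph{good} if $c\in I(M,\ell)$ for every measure structure $M$ and every sequence $\ell$ with $\dom(\ell)\leq\theta_M$ and $\sup\ran(\ell)<c$.
\end{definition}

\begin{lemma}
\label{reduction}
There are $A\subseteq\kappa^+$, $\theta<\mu$, and a set $t$ of good ordinals such that $V=L[A,t]$, $\otp(t)=\omega\cdot\theta$, and $t$ contains none of its limit points.
\end{lemma}
\begin{proof}
We first assign to each ordinal $\alpha$ which is not good a pair $(a_\alpha,w_\alpha)$ from which $\alpha$ can be computed by a fixed absolute procedure. Here $a_\alpha\in H_\mu$, and $w_\alpha$ is a sequence of ordinals below $\alpha$ of length less than $\mu$.

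If $\alpha<\mu$, let $a_\alpha=\alpha$ and let $w_\alpha$ be empty. Otherwise, fix $M$ and $\ell$ witnessing that $\alpha$ is not good. Let $\langle\gamma_\zeta:\zeta\in Ord\rangle$ enumerate $I(M,\ell)$, and let $\nu$ be least such that $\gamma_\nu>\alpha$. Since $I(M,\ell)$ is closed, $\nu$ is zero or a successor. Since $\alpha\notin I(M,\ell)$, every $\zeta<\nu$ satisfies $\zeta\leq\gamma_\zeta<\alpha$. Let $\ell'=\ell^\frown\langle\nu\rangle$, and use Fact \ref{kunen} to write
\[
\alpha=j^{\ell'}(f)\bigl(e^{\ell'}(\iota_1,\zeta_1),\dots,e^{\ell'}(\iota_n,\zeta_n)\bigr).
\]
Each $\zeta_i$ is less than $\nu$ or less than an entry of $\ell$, so $\zeta_i<\alpha$. Let $w_\alpha$ list the entries of $\ell$, the $\zeta_i$, and the predecessor of $\nu$ if it has one. Let $a_\alpha$ record $M$, $f$, $\dom(\ell)$, the $\iota_i$, and whether $\nu=0$.

Now let $u$ be the least superset of $s$ which includes $\ran(w_\alpha)$ for each of its elements $\alpha$ that is not good. Then $|u|\leq\kappa^+$. Let $g$ be the increasing enumeration of $u$, and let $t_0$ be the set of good ordinals in $u$. Choose $A\subseteq\kappa^+$ coding $g^{-1}[s]$, $g^{-1}[t_0]$, and the function
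\[
i\mapsto\bigl(a_{g(i)},\,g^{-1}\circ w_{g(i)}\bigr)\qquad(g(i)\notin t_0).
\]
In $L[A,t_0]$ we can compute $g$ by recursion. If $i\in g^{-1}[t_0]$, then $g(i)$ is the least element of $t_0$ not yet enumerated. Otherwise $g\rest i$ and $A$ give us $(a_{g(i)},w_{g(i)})$, and hence $g(i)$. So $s\in L[A,t_0]$.

Remove from $t_0$ its limit points, and then finitely many of its largest elements, to obtain a set $t$ whose order type has the form $\omega\cdot\theta$. Every limit point of $t_0$ is a limit point of $t$. So after enlarging $A$ to record which limit points of $t$ belong to $t_0$, we have $t_0\in L[A,t]$.
\end{proof}

\begin{lemma}
\label{few measurables}
There are $A\subseteq\kappa^+$ and $\theta<\mu$ such that no inner model containing $A$ has $\theta$ measurable cardinals above $\kappa^+$.
\end{lemma}
\begin{proof}
Suppose not. Take $A$, $\theta$, and $t$ from Lemma \ref{reduction}. Some inner model containing $A$ has $\theta+\theta+2$ measurable cardinals above $\kappa^+$, and so has $\theta+1$ of them above $\max(\kappa^+,\theta)$. Thus there is a measure structure $M$ with $A\in M$ and $\theta_M=\theta$.

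Split $t$ into consecutive blocks $C_\iota$ of order type $\omega$, for $\iota<\theta$, and let $d_\iota=\sup C_\iota$. Since $t$ contains none of its limit points,
\begin{align}
\label{gap}
\sup_{\iota'<\iota}d_{\iota'}<\min C_\iota.
\end{align}

We define $\ell_\iota\leq d_\iota$ by recursion on $\iota<\theta$. By (\ref{gap}), $\sup\ran(\ell\rest\iota)<\min C_\iota$. The elements of $C_\iota$ are good, so $C_\iota\subseteq I(M,\ell\rest\iota)$. This class is closed, so it also contains $d_\iota$. Let $\ell_\iota$ be the index of $d_\iota$ in its increasing enumeration. Then $j^\ell(\lambda_\iota)=d_\iota$, and each element of $C_\iota$ is a critical point in block $\iota$ of the iteration.

Iterate $M^\ell$ through all the ordinals by its last measure $j^\ell(U_\theta)$. Let $N$ be the union of the rank initial segments of the iterates below their critical points. Then $N$ is an inner model of $ZFC$ which agrees with $M^\ell$ below rank $j^\ell(\lambda_\theta)$. In particular, $A\in N$, the models $M$ and $N$ have the same subsets of $\kappa^+$, and $\langle j^\ell(U_\iota):\iota<\theta\rangle$ is a discrete sequence of measures of $N$.

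\begin{claim}
$C=\langle C_\iota:\iota<\theta\rangle$ is a Prikry system over $N$.
\end{claim}
\begin{proof}
Let $X=\langle X_\iota:\iota<\theta\rangle\in N$ with $X_\iota\in j^\ell(U_\iota)$ for all $\iota$. Then $X\in M^\ell$, so $X=j^\ell(f)(e_1,\dots,e_n)$ as in Fact \ref{kunen}. Consider $\iota<\theta$ and $c\in C_\iota$ such that $c$ exceeds every $e_i$ which is below $d_\iota$. This excludes only finitely many elements of $t$, so it suffices to show $c\in X_\iota$.

Use variables $\vec y$ for the $e_i$ below $d_\iota$ and $\vec y\,'$ for the others, and write $\forall^*$ for the corresponding strings of measure quantifiers. Since $j^\ell(\iota)=\iota$ and $X_\iota\in j^\ell(U_\iota)$, Fact \ref{kunen} gives
\[
M\models\forall^*\vec y\ \forall^*\vec y\,'\ \forall^\iota z\ \bigl(z\in f(\vec y,\vec y\,')(\iota)\bigr).
\]
The measures associated with $\vec y\,'$ are $\lambda_\iota^+$-complete in $M$, so their quantifiers commute with $\forall^\iota z$. Hence
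\[
M\models\forall^*\vec y\ \forall^\iota z\ \forall^*\vec y\,'\ \bigl(z\in f(\vec y,\vec y\,')(\iota)\bigr).
\]
Apply Fact \ref{kunen} again, with $c$ inserted among the $e_i$. It gives $c\in X_\iota$.
\end{proof}

Now $V=L[A,t]\subseteq N[C]$. By Fact \ref{fuchs}, every subset of $\kappa^+$ belongs to $N$, and therefore to $M$. This is impossible, because $|M|=\kappa^+$.
\end{proof}

From now on, fix $A$ and $\theta$ as in Lemma \ref{few measurables} and let $K=K(A)$. Let $\langle U_\iota:\iota<\theta'\rangle$ list the total measures of $K$ with critical points $d_\iota>\mu$, so that $\theta'<\mu$. Let $C$ be the Prikry system given by Fact \ref{covering}. For $c\in\tilde C$, let $\iota(c)$ be the index with $c\in C_{\iota(c)}$. We need the following version of the usual indiscernibility of Prikry sequences.

\begin{lemma}
\label{indiscernibility}
Suppose $\Xi\in K|\mu$, and $R\in K$ is a relation between elements of $\Xi$ and finite sets of ordinals. Then there are a finite $e\subseteq\tilde C$ and a set $T\in K|\mu$ such that, for all $\xi\in\Xi$ and all $c_1<\dots<c_k$ in $\tilde C\setminus e$,
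\[
R(\xi,e\cup\{c_1,\dots,c_k\})\iff\bigl(\xi,\langle\iota(c_1),\dots,\iota(c_k)\rangle\bigr)\in T.
\]
\end{lemma}
\begin{proof}
For $\sigma=\langle\iota_1,\dots,\iota_k\rangle\in(\theta')^{<\omega}$, let $R^\sigma(\xi,w)$ mean that
\[
K\models\forall^{\iota_1}y_1\cdots\forall^{\iota_k}y_k\ R(\xi,w\cup\{y_1,\dots,y_k\}).
\]
For a finite set of ordinals $e$, let $X^e_\iota$ be the set of $c<d_\iota$ such that, for all $\xi\in\Xi$, all $\sigma$, and all finite $a\subseteq c$,
\begin{align}
\label{typical}
R^\sigma(\xi,e\cup a\cup\{c\})\iff R^{\langle\iota\rangle^\frown\sigma}(\xi,e\cup a).
\end{align}
For fixed $\xi$, $\sigma$, and $a$, this holds for $U_\iota$-almost all $c$. So $X^e_\iota\in U_\iota$, by completeness and normality. Call $c\in\tilde C$ \emph{$e$-typical} if $c\in X^e_{\iota(c)}$. Since $\langle X^e_\iota:\iota<\theta'\rangle\in K$, all but finitely many elements of $\tilde C$ are $e$-typical. Also, an $e$-typical point $c$ remains typical when ordinals below $c$ are added to $e$.

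Start with $e=\emptyset$. As long as some point of $\tilde C\setminus e$ is not $e$-typical, add the largest such point to $e$. By the last remark, the points added form a decreasing sequence. So the process stops at a finite $e$ for which every point of $\tilde C\setminus e$ is $e$-typical.

Let $T=\{(\xi,\sigma):R^\sigma(\xi,e)\}$. This is a subset in $K$ of an element of $K|\mu$, so $T\in K|\mu$ provided $K|\mu$ contains all such subsets. It does, by acceptability, since $\mu$ is a cardinal of $K$. The required equivalence follows by applying (\ref{typical}) to $c_k,c_{k-1},\dots,c_1$ in turn.
\end{proof}

\begin{lemma}
\label{one parameter}
There is $B\subseteq\kappa^+$ such that every subset of $\kappa^+$ belongs to $L[T,B]$ for some $T\in K|\mu$.
\end{lemma}
\begin{proof}
Let $J=\{(\iota,n):\iota<\theta'\wedge n<\otp(C_\iota)\}$. Ordered lexicographically, $J$ is isomorphic to $\tilde C$. For finite $v\subseteq J$, let $C(v)$ be the corresponding subset of $\tilde C$.

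By Fact \ref{covering}, there are $h_0\in K$ and $\rho_0<\mu$ such that every element of $s$ has the form $h_0(\xi,C(v))$ with $\xi<\rho_0$. Let
\[
S=\{(\xi,v)\in\rho_0\times[J]^{<\omega}:h_0(\xi,C(v))\in s\}.
\]
Both $J$ and $S$ belong to $H_\mu$. Let $B\subseteq\kappa^+$ code them.

Fix $x\subseteq\kappa^+$, and let $\lambda>\mu$ be a regular cardinal with $s\subseteq\lambda$ and $x\in L_\lambda[s]$. Apply Fact \ref{covering} to a function $F$ which enumerates $s$ and incorporates Skolem functions for $(L_\lambda[s],\in,s,x)$. We get $h_1\in K$ and $\rho_1<\mu$ such that
\[
Y=\{h_1(\xi,C(v)):\xi<\rho_1\wedge v\in[J]^{<\omega}\}
\]
includes $\kappa^+\cup s$ and is the set of ordinals of an elementary substructure of $(L_\lambda[s],\in,s)$ containing $x$. The transitive collapse of this substructure fixes $x$. Therefore
\[
x\in L[\bar s],\qquad\text{where }\bar s=\{\otp(Y\cap\alpha):\alpha\in s\}.
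\]
It remains to compute $\bar s$ from $B$ and an element of $K|\mu$.

Call $(k,\xi,v)$ a \emph{name} if $k\in\{0,1\}$, $\xi<\rho_k$, and $v\in[J]^{<\omega}$. Its \emph{value} is $h_k(\xi,C(v))$. Preorder the names by their values.

\begin{claim}
This preorder belongs to $L[T,B]$ for some $T\in K|\mu$.
\end{claim}
\begin{proof}
For a finite set of ordinals $w$ and a finite $a\subseteq\omega$, let $w[a]$ be the set of elements of $w$ whose positions in its increasing enumeration belong to $a$. Let $\Xi$ be the set of tuples $(k,\xi,a,k',\xi',a')$ with $k,k'\in\{0,1\}$, $\xi<\rho_k$, $\xi'<\rho_{k'}$, and $a,a'\in[\omega]^{<\omega}$. Define $R\in K$ by
\[
R\bigl((k,\xi,a,k',\xi',a'),w\bigr)\iff h_k(\xi,w[a])\leq h_{k'}(\xi',w[a']),
\]
for finite $w\subseteq\sup_\iota d_\iota$, reading undefined values as $0$. Take $e$ and $T$ from Lemma \ref{indiscernibility}, and write $e=C(v_e)$.

Given names $(k,\xi,v)$ and $(k',\xi',v')$, let $v^*=v\cup v'\cup v_e$. Let $a$ and $a'$ be the sets of positions of $v$ and $v'$ in $v^*$. Let $\sigma$ list the first coordinates of the elements of $v^*\setminus v_e$, in order. Then
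\[
h_k(\xi,C(v))\leq h_{k'}(\xi',C(v'))\iff\bigl((k,\xi,a,k',\xi',a'),\sigma\bigr)\in T.
\]
The right side refers only to the two names, the finite set $v_e$, and $T$.
\end{proof}

The values of the names $(1,\xi,v)$ are exactly the elements of $Y$. The values of the names $(0,\xi,v)$ with $(\xi,v)\in S$ are exactly the elements of $s$. If a name of the second kind has value $\alpha$, then $\otp(Y\cap\alpha)$ is the length of the preorder on the names of the first kind strictly below it. So $\bar s\in L[T,B]$, and hence $x\in L[T,B]$.
\end{proof}

The sequence of $K$ has fewer than $\mu$ total measures, and $\mu$ is regular. So there is $\eta<\mu$ such that every total measure of $K$ indexed below $\mu$ belongs to $K|\eta$. Let $A'\subseteq\kappa^+$ code $A$, $B$, and $K|\eta$. No inner model containing $A'$ has $\theta$ measurable cardinals above $\kappa^+$. Thus $K'=K(A')$ exists and has at most $\kappa^+$ measurable cardinals.

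\begin{lemma}
\label{absorption}
$K|\mu\in K'$.
\end{lemma}
\begin{proof}
Let $K^*$ be $K(A)$ as computed in $K'$. If $\nu$ is a sufficiently large singular cardinal, then $\nu$ is not measurable in $K'$, so it is singular there. Applying Fact \ref{core model}(\ref{weak covering}) both in $K'$ and in $V$, we get
\[
(\nu^+)^{K^*}=(\nu^+)^{K'}=\nu^+.
\]
By Fact \ref{core model}(\ref{universal}), $K^*$ is a non-dropping normal iterate of $K$. It suffices to show that the iteration uses no measure indexed below $\mu$, since then $K|\mu=K^*|\mu$.

Suppose otherwise. Let $U$ be the first measure used and let $\lambda$ be its critical point. Then $U$ is total on $K$ and is indexed below $\mu$. So $U\in K|\eta$, and therefore $U\in K'$. The models $K$ and $K^*$ have the same subsets of $\lambda$. Since $U$ has Mitchell order zero and the later critical points are larger than $\lambda$, the sequence of $K^*$ has no total measure on $\lambda$.

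Copy the iteration from $K$ to $K^*$ along the ultrapower map $j_U:K\to Ult(K,U)$. Since $K$ is iterable, this gives an elementary embedding $\pi$ from $K^*$ into a transitive class, and $\pi$ agrees with $j_U$ on $P(\lambda)\cap K$. So $U$ is the $K^*$-ultrafilter derived from $\pi$ and $\lambda$. It follows that $Ult(K^*,U)$ is wellfounded.

This ultrapower can be formed in $K'$. Hence $K'$ has an elementary embedding from $K^*$ into a transitive class with critical point $\lambda$. That contradicts Fact \ref{core model}(\ref{rigid}), applied in $K'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main thm}]
We show that $A'$ is as required. The first clause was noted above. By Lemmas \ref{one parameter} and \ref{absorption}, every subset of $\kappa^+$ belongs to $K'$. So $H_\mu\subseteq K'$.

Apply Fact \ref{covering} to $A'$, obtaining a Prikry system $C'$ over $K'$. The sequence of order types of its members lies in $H_\mu$, and so in $K'$. By Fact \ref{fuchs}, $K'[C']$ is a generic extension of $K'$. Choose $h\in K'$ and $\rho<\mu$ such that every element of $s$ has the form $h(\xi,C'(v))$ with $\xi<\rho$, in the notation of Lemma \ref{one parameter}. The set of pairs $(\xi,v)$ with $\xi<\rho$ and $h(\xi,C'(v))\in s$ also lies in $H_\mu$, and so in $K'$. Therefore $s\in K'[C']$ and $V=K'[C']$.
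\end{proof}

\begin{proof}[Proof of Corollary \ref{main cor}]
Every $x\subseteq\kappa$ belongs to $K'|\mu$. Collapse an elementary substructure of $K'|\mu$ which has cardinality $\kappa$, contains $x$, and meets $\kappa^+$ in an ordinal $\xi>\kappa$. This shows that $x$ belongs to an iterable premouse over $(\xi,A'\cap\xi)$ of cardinality $\kappa$.

Fix $\xi$. Any two such premice can be compared using measures with critical points above $\xi$. Hence their orders of construction on $P(\kappa)$ are compatible: one is an initial segment of the other. The union of these orders is a wellorder whose proper initial segments have cardinality at most $\kappa$. So each $\xi<\kappa^+$ accounts for at most $\kappa^+$ subsets of $\kappa$, and $2^\kappa=\kappa^+$.
\end{proof}

\section{Open Problems}

Lemma \ref{few measurables} uses that the whole universe is constructed from $s$. It gives no information when $s$ is adjoined to a model which already has many large cardinals. We do not know whether the conclusion survives when that model is canonical.

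\begin{question}
Suppose $M$ is an iterable proper class premouse and $s$ is an $\omega$-sequence of ordinals which is set generic over $M$. Must $M[s]$ satisfy $CH$?
\end{question}

There is a parallel question under determinacy. Assuming $AD^++V=L(P(\mathbb R))$, the model $HOD_x$ satisfies $CH$ for every real $x$. The usual proof relies on the basis theorem for $\Sigma^2_1(x)$, and it does not carry over to parameters which are sequences of ordinals.

\begin{question}
Assume $AD^++V=L(P(\mathbb R))$. Does $HOD_s$ satisfy $CH$ for every $\omega$-sequence $s$ of ordinals?
\end{question}

\end{document}
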